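\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{ThA}{Theorem A}
\newtheorem*{ThB}{Theorem B}
\newtheorem*{ThC}{Theorem C}
\newtheorem*{ThD}{Theorem D}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bmo}{\mathrm{BMO}}

\begin{document}

\title[The Dini--Lipschitz Test for Double Fourier Series]{An Exponential Estimate and the Dini--Lipschitz Test for Almost Everywhere Convergence of Double Fourier Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an exponential estimate for the rectangular partial sums of a bounded function of two variables. It implies that a double Fourier series converges almost everywhere over rectangles if the modulus of continuity of the function is $o(1/\log(1/\delta))$. This removes the triple logarithm from Oskolkov's theorem of 1974, and the resulting condition cannot be weakened.
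\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/2\pi\mathbb Z$. We regard functions on $\T$ and $\T^2$ as periodic complex-valued functions on $\R$ and $\R^2$. For a continuous $f$ put
\[
\omega(f,\delta)=\sup_{|h|\le\delta}\|f(\cdot+h)-f\|_\infty .
\]
In one variable, the partial sums $S_nf$ of the Fourier series satisfy the classical inequality (see \cite{Zy})
\begin{equation}\label{leb}
\|S_nf-f\|_\infty\le C\,\omega(f,1/n)\log n,\qquad n\ge2 .
\end{equation}
So they converge uniformly under the Dini--Lipschitz condition
\begin{equation}\label{DL}
\omega(f,\delta)=o\left(\frac1{\log(1/\delta)}\right),\qquad\delta\to0 .
\end{equation}
Almost everywhere convergence needs no smoothness at all. By the theorems of Carleson \cite{Ca} and Hunt \cite{Hu}, it holds in $L^p(\T)$ for every $p>1$.

For $f\in L^1(\T^2)$ and $z=(x,y)$ consider the rectangular sums
\[
S_{mn}f(z)=\sum_{|j|\le m}\sum_{|k|\le n}\widehat f(j,k)e^{i(jx+ky)},\qquad
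S_N^*f=\max_{0\le m,n\le N}|S_{mn}f| .
\]
The series \emph{converges over rectangles} at $z$ if $S_{mn}f(z)$ has a finite limit as $\min(m,n)\to\infty$. The square sums $S_{nn}f$ converge a.e. for $f\in L^p(\T^2)$, $p>1$ (Fefferman \cite{Fe2} and Sj\"olin \cite{Sj}; Tevzadze \cite{Te} for $p=2$). For rectangular sums, C.~Fefferman \cite{Fe1} proved the following.

\begin{ThA}
There is a function $f\in C(\T^2)$ whose Fourier series diverges over rectangles everywhere.
\end{ThA}

This raises the question of how much smoothness restores a.e. convergence. Let $\omega$ be a modulus of continuity, that is, a continuous nondecreasing subadditive function with $\omega(0)=0$. Let $H^\omega$ be the class of $f\in C(\T^2)$ with $\omega(f,\delta)=O(\omega(\delta))$. The problem is to describe those $\omega$ for which every $f\in H^\omega$ has an a.e. convergent series. It is enough that $\omega(\delta)=O(\log^{-1-\varepsilon}(1/\delta))$ for some $\varepsilon>0$ (see \cite{Sj,Zh}). In 1973 M.~Bakhbukh and E.~M.~Nikishin \cite{BN} showed that one cannot take $\varepsilon=0$.

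\begin{ThB}
There is a function $f\in C(\T^2)$ with $\omega(f,\delta)=O(1/\log(1/\delta))$ whose Fourier series diverges over rectangles on a set of positive measure.
\end{ThB}

A year later K.~I.~Oskolkov \cite{Os} obtained the following test.

\begin{ThC}
If $f\in C(\T^2)$ and
\[
\omega(f,\delta)=o\left(\frac1{\log(1/\delta)\,\log\log\log(1/\delta)}\right),\qquad\delta\to0,
\]
then the Fourier series of $f$ converges over rectangles almost everywhere.
\end{ThC}

U.~Goginava has recently given an extension of this test to $\bmo$ \cite{Go3}, and related tests in terms of integral moduli of continuity \cite{Go1,Go2}. To our knowledge, the gap between Theorems B and C has remained open.

The size of the gap has a simple explanation. Let $\|f\|_\infty\le1$. Hunt's exponential estimate in one variable and the Lebesgue constants in the other give
\[
|\{S_N^*f>t\log N\}|\le Ce^{-ct}.
\]
Along $N=2^{2^k}$, the Borel--Cantelli lemma then requires $t$ of order $\log k$, which is of order $\log\log\log N$.

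For square sums, a way to obtain exponential estimates was found by Goginava, Gogoladze and Karagulyan \cite{GGK}.

\begin{ThD}
Let $|f|\log^+|f|$ be integrable on $\T^2$ and let $A>0$. Then the arithmetic means of the sequence $\exp(A|S_{nn}f-f|)-1$ tend to zero almost everywhere.
\end{ThD}

They reduce the double sum to one-dimensional operators acting along lines, deduce a $\bmo$-estimate from a one-dimensional theorem, and apply the John--Nirenberg theorem. Their reduction uses the equality $m=n$. We also use a $\bmo$-estimate and the John--Nirenberg theorem, applied not to the whole sum but to blocks of scales of its kernel, with the $\bmo$ norm taken in the space variable. We then show that the main contribution comes from a staircase of blocks, along which the exponential estimates can be multiplied. This gives our main result.

\begin{theorem}\label{main}
There are absolute constants $C,c>0$ such that, for all $f\in L^\infty(\T^2)$ and $N\ge2$,
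\[
\left|\left\{z\in\T^2:\ S_N^*f(z)>C\|f\|_\infty\log N\right\}\right|\le C\exp\left(-c(\log N)^{1/3}\right).
\]
\end{theorem}

We do not claim that the exponent $1/3$ is optimal. Any positive exponent would serve in what follows.

Theorem \ref{main} shows that the triple logarithm in Theorem C is not needed, even if smoothness is measured in $\bmo$. Write $g_Q$ for the mean of $g$ over a set $Q$, and put
\[
\|g\|_{\bmo}=\sup_Q\,(|g-g_Q|)_Q,\qquad
\omega_{\bmo}(f,\delta)=\sup_{|h|\le\delta}\|f(\cdot+h)-f\|_{\bmo},
\]
where $Q$ runs over the squares in $\R^2$. Clearly $\omega_{\bmo}(f,\delta)\le2\omega(f,\delta)$.

\begin{theorem}\label{conv}
Let $f\in\bmo(\T^2)$ and $\omega_{\bmo}(f,\delta)=o(1/\log(1/\delta))$. Then the Fourier series of $f$ converges over rectangles to $f$ almost everywhere. In particular, this holds for every $f\in C(\T^2)$ satisfying \eqref{DL}. If $o$ is replaced by $O$, then $\sup_{m,n}|S_{mn}f|<\infty$ almost everywhere.
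\end{theorem}

In the uniform norm, the two-dimensional form of \eqref{leb} contains a product of two logarithms. Almost everywhere one logarithm is enough, and it cannot be omitted.

\begin{theorem}\label{rate}
{\rm(a)} There is an absolute constant $C$ with the following property. If $f\in C(\T^2)$, then for a.e. $z$ and all $m,n\ge n_0(z,f)$,
\[
|S_{mn}f(z)-f(z)|\le C\big(\omega(f,1/m)\log m+\omega(f,1/n)\log n\big).
\]

{\rm(b)} Let $\omega$ be a modulus of continuity, and let $\Lambda$ be an infinite set of positive integers along which $\lambda\,\omega(1/\lambda)\to\infty$. Then there is $f\in H^\omega$ such that, at every point $z$,
\[
\max_{\lambda\le m,n\le2\lambda}|S_{mn}f(z)-f(z)|\ge\tfrac17\,\omega(1/\lambda)\log\lambda
\]
for infinitely many $\lambda\in\Lambda$.
\end{theorem}

These results give a complete solution of the problem stated above.

\begin{theorem}\label{crit}
The Fourier series of every $f\in H^\omega$ converges over rectangles almost everywhere if and only if
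\begin{equation}\label{cond}
\lim_{\delta\to0}\omega(\delta)\log(1/\delta)=0 .
\end{equation}
If \eqref{cond} fails, then the series of some $f\in H^\omega$ diverges almost everywhere.
\end{theorem}

Theorem \ref{rate}(b) and the necessity in Theorem \ref{crit} are an adaptation of the examples in \cite{Fe1,BN}, included for completeness. The one-dimensional content of Lemma \ref{Lbmo} below is Hunt's exponential estimate \cite{Hu}. The selection of frequencies with large local Fourier coefficients in Lemma \ref{Ldeep} goes back to Carleson \cite{Ca}, and the smooth decomposition of the kernel is that of Fefferman \cite{Fe3}. The count of staircases in Lemma \ref{Lstair} is the usual path-counting argument of percolation theory.

\section{Notations and lemmas}

The letters $C,c$ denote positive absolute constants, which may change from line to line. We write $A\lesssim B$ for $A\le CB$. On the line put
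\[
\widehat g(\tau)=\int_\R g(t)e^{-i\tau t}\,dt,\qquad
P_rg(x)=\frac1{2\pi}\int_{-\infty}^r\widehat g(\tau)e^{i\tau x}\,d\tau .
\]
The theorems of Carleson--Hunt and M.~Riesz (see \cite{Ca,Hu,Gr}) state that
\begin{equation}\label{CH}
\Big\|\sup_r|P_rg|\Big\|_2\lesssim\|g\|_2,\qquad
\|P_rg\|_p\lesssim p\|g\|_p\quad(2\le p<\infty).
\end{equation}
We also use the periodic version $\|\sup_n|S_ng|\|_2\lesssim\|g\|_2$ of the first inequality.

The John--Nirenberg theorem \cite{JN} is needed in the following form. Let $\Delta_0$ be a dyadic interval and let $(|F|)_{\Delta_0}\le B$. Suppose that for each dyadic $\Delta\subset\Delta_0$ there is a number $\kappa$ with $(|F-\kappa|)_\Delta\le B$. Then
\begin{equation}\label{JN}
\frac1{|\Delta_0|}\int_{\Delta_0}\exp(c|F|/B)\le C .
\end{equation}

Fix a smooth even function $\phi$ such that $0\le\phi\le1$, $\phi=1$ on $[-1/2,1/2]$ and $\phi=0$ outside $(-1,1)$. For integers $0\le u\le v$, we call the set $I=(u,v]=\{u+1,\dots,v\}$ a \emph{range of scales}. Put $\#I=v-u$ and
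\[
K_I(t)=\frac{\phi(2^ut)-\phi(2^vt)}{t}.
\]
If $I=\{j\}$, we write $j$ in place of $I$. Then $K_I=\sum_{j\in I}K_j$ and $K_j(t)=2^j\psi(2^jt)$, where $\psi(t)=(\phi(t/2)-\phi(t))/t$ is smooth and compactly supported. Hence
\begin{equation}\label{K}
\operatorname{supp}K_I\subset[-2^{-u},2^{-u}],\qquad\|K_I\|_1\lesssim\#I,\qquad\|K_I'\|_1\lesssim2^v .
\end{equation}
Consider the operators
\[
H_I^\xi g(x)=\int_\R g(x+t)e^{-i\xi t}K_I(t)\,dt,\qquad H_I^*g=\sup_{\xi\in\R}|H_I^\xi g| .
\]

\begin{lemma}\label{Lone}
Uniformly in $I$ and $\xi$, we have $\|H_I^*g\|_2\lesssim\|g\|_2$ and $\|H_I^\xi g\|_p\lesssim p\|g\|_p$ for $2\le p<\infty$.
\end{lemma}

\begin{proof}
By density we may assume that $g$ is a Schwartz function. Since $tK_I(t)$ is a difference of two dilates of $\phi$, we have $\|(\widehat{K_I})'\|_1\le2\|\widehat\phi\|_1$. The function $\widehat{K_I}$ vanishes at infinity, so
\[
H_I^\xi g(x)=\frac1{2\pi}\int_\R\widehat{K_I}(\xi-\tau)\widehat g(\tau)e^{i\tau x}\,d\tau
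=\int_\R(\widehat{K_I})'(r)\,P_{\xi-r}g(x)\,dr .
\]
Both bounds now follow from \eqref{CH}.
\end{proof}

Until the end of Lemma \ref{Ldeep}, $f$ is a Borel function on $\R^2$ with $|f|\le1$. For $\zeta=(\xi,\eta)\in\R^2$ and ranges of scales $I,J$, define
\begin{gather*}
T_{I,J}^\zeta(z)=\iint_{\R^2}f(x+t,y+s)e^{-i(\xi t+\eta s)}K_I(t)K_J(s)\,dt\,ds,\\
T_{I,J}^*(z)=\sup_{\zeta\in\R^2}|T_{I,J}^\zeta(z)| .
\end{gather*}
A change of variables gives
\[
|T_{I,J}^\zeta(z)|=\left|\iint_{\R^2}f(t,s)e^{-i(\xi t+\eta s)}K_I(t-x)K_J(s-y)\,dt\,ds\right| .
\]
Therefore, by \eqref{K}, for nonempty $I,J$ and $z'=(x',y')$,
\begin{equation}\label{lip}
\left||T_{I,J}^\zeta(z)|-|T_{I,J}^\zeta(z')|\right|
\lesssim\#J\cdot2^{\max I}|x-x'|+\#I\cdot2^{\max J}|y-y'| .
\end{equation}
The constant does not depend on $\zeta$, so the same bound holds for $T_{I,J}^*$.

The next lemma is a $\bmo$-estimate on horizontal lines. It is important that it holds for \emph{every} $y$.

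\begin{lemma}\label{Lbmo}
Let $I=(u,v]$ and $J$ be nonempty ranges of scales. For every $y\in\R$ and every dyadic interval $\Delta_0$ of length $2^{-u}$,
\[
\frac1{|\Delta_0|}\int_{\Delta_0}\exp\left(\frac{c\,T_{I,J}^*(x,y)}{\#J}\right)dx\le C .
\]
\end{lemma}

\begin{proof}
Let $\Delta\subset\Delta_0$ be a dyadic interval of length $2^{-w}$. Split $I$ into $I'=\{j\in I:j\le w\}$ and $I''=\{j\in I:j>w\}$. Then
\[
|T_{I,J}^*-T_{I',J}^*|\le T_{I'',J}^* .
\]
By \eqref{lip}, the oscillation of $T_{I',J}^*(\cdot,y)$ on $\Delta$ is at most $C\,\#J$.

The kernel $K_{I''}$ is supported in $[-|\Delta|,|\Delta|]$. So for $x\in\Delta$,
\[
T_{I'',J}^*(x,y)\le\int_\R|K_J(s)|\,H_{I''}^*\big(\mathbf 1_{3\Delta}f(\cdot,y+s)\big)(x)\,ds,
\]
where $3\Delta$ is the concentric interval of triple length. By Lemma \ref{Lone}, the Cauchy--Schwarz inequality and \eqref{K}, the mean of the right side over $\Delta$ is at most $C\,\#J$.

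Thus the mean deviation of $T_{I,J}^*(\cdot,y)$ on $\Delta$ from a suitable constant is at most $C\,\#J$. For $\Delta=\Delta_0$ the set $I'$ is empty, and this constant may be taken to be zero. It remains to apply \eqref{JN}.
\end{proof}

Let $M\ge M_0$ be an integer, where $M_0$ is a large absolute constant. Put
\[
\ell=M^2,\qquad L=M\ell=M^3,\qquad Q_0=[0,1)^2 .
\]
We divide $(0,L]$ into the ranges $I_a=((a-1)\ell,a\ell]$, $a=1,\dots,M$. A pair $(a,b)\in\{1,\dots,M\}^2$ is called a \emph{block}. It lies in column $a$ and row $b$. Put
\[
X_{ab}(z)=T_{I_a,I_b}^*(z).
\]
A set $U$ of blocks is an \emph{upper set} if, together with $(a,b)$, it contains all blocks $(a',b')$ with $a'\ge a$ and $b'\ge b$. Such a set is determined by a monotone lattice path, so there are $\binom{2M}{M}\le4^M$ upper sets. Define
\[
U^\circ=\{(a,b)\in U:\ (a-2,b-2)\in U\},\qquad\partial U=U\setminus U^\circ .
\]
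Then $U^\circ$ is again an upper set. We call $\partial U$ the \emph{staircase} of $U$.

\begin{lemma}\label{Lstair}
There is a set $E_1\subset Q_0$ with $|E_1|\le e^{-M}$ such that
\[
\sum_{(a,b)\in\partial U}X_{ab}(z)\lesssim L
\]
for all $z\in Q_0\setminus E_1$ and all upper sets $U$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be a set of blocks with at most one block in each column. We first show that
\begin{equation}\label{chain}
\int_{Q_0}\exp\Big(\frac c\ell\sum_{(a,b)\in\mathcal B}X_{ab}(z)\Big)\,dz\le C^M .
\end{equation}
Fix $y$. If $(a,b)\in\mathcal B$, let $Y_a(x)$ be the supremum of $X_{ab}(\cdot,y)/\ell$ over the dyadic interval of length $2^{-a\ell}$ containing $x$. If $\mathcal B$ has no block in column $a$, put $Y_a=0$. In the first case \eqref{lip} gives
\[
X_{ab}(x,y)/\ell\le Y_a(x)\le X_{ab}(x,y)/\ell+C .
\]
By Lemma \ref{Lbmo}, the mean of $e^{cY_a}$ over any dyadic interval of length $2^{-(a-1)\ell}$ is at most $C$. The functions $Y_1,\dots,Y_{a-1}$ are constant on such an interval. Hence
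\[
\int_0^1e^{c(Y_1+\dots+Y_a)}\,dx\le C\int_0^1e^{c(Y_1+\dots+Y_{a-1})}\,dx .
\]
Iterating this inequality and integrating in $y$, we obtain \eqref{chain}. By the symmetry between $x$ and $y$, \eqref{chain} also holds if $\mathcal B$ has at most one block in each row.

Now let $U$ be an upper set. For the rows and columns that meet $U$, put
\[
\alpha(b)=\min\{a:(a,b)\in U\},\qquad\beta(a)=\min\{b:(a,b)\in U\} .
\]
Take $(a,b)\in\partial U$. If $(a-2,b)\notin U$, then $a$ equals $\alpha(b)$ or $\alpha(b)+1$. If $(a-2,b)\in U$, then $b$ equals $\beta(a-2)$ or $\beta(a-2)+1$, because $(a-2,b-2)\notin U$. So $\partial U$ is covered by two sets with at most one block in each row and two sets with at most one block in each column.

From \eqref{chain} and the inequalities of H\"older and Chebyshev we get, for any $A>0$,
\[
\Big|\Big\{z\in Q_0:\sum_{(a,b)\in\partial U}X_{ab}(z)>AL\Big\}\Big|\le C^Me^{-cAM/4}.
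\]
Let $E_1$ be the union of these sets over all upper sets $U$. Then $|E_1|\le(4C)^Me^{-cAM/4}\le e^{-M}$ if $A$ is a large enough absolute constant.
\end{proof}

We say that the block $(a,b)$ is \emph{active} for the pair $(z,\zeta)$ if
\[
|T_{j,k}^\zeta(z)|>1/L\quad\text{for some }j\in I_a,\ k\in I_b .
\]
An active block confines $\zeta$ to the neighbourhood of a short list of frequencies. This allows us to control the finer scales in both variables. Put
\[
J_b=((b-1)\ell,L]=I_b\cup\dots\cup I_M .
\]

\begin{lemma}\label{Ldeep}
There is a set $E_2\subset Q_0$ with $|E_2|\lesssim e^{-cM}$ and the following property. If $z\in Q_0\setminus E_2$, $\zeta\in\R^2$, and $(a,b)$ is active for $(z,\zeta)$, then
\[
|T_{I_{a'},J_{b'}}^\zeta(z)|\le2\ell
\]
for all blocks $(a',b')$ with $a'\ge a+2$ and $b'\ge b+2$.
\end{lemma}

\begin{proof}
Fix a block $(a,b)$. Divide $Q_0$ into dyadic rectangles $R$ of size $2^{-(a+1)\ell}\times2^{-(b+1)\ell}$, and choose a point $z_R=(x_R,y_R)$ in each of them.

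For $j\in I_a$ and $k\in I_b$ we have $T_{j,k}^{(2^j\xi,2^k\eta)}(z_R)=\widehat h(\xi,\eta)$, where
\[
h(t,s)=f(x_R+2^{-j}t,\,y_R+2^{-k}s)\,\psi(t)\psi(s).
\]
This function is bounded by an absolute constant and supported in $[-2,2]^2$. Hence $\|\widehat h\|_2\lesssim1$ and $\|\nabla\widehat h\|_\infty\lesssim1$.

Take a maximal $1$-separated subset of $\{|\widehat h|>1/(2L)\}$. The discs of radius $c/L$ about its points are disjoint, and $|\widehat h|>1/(4L)$ on them. So this subset has at most $CL^4$ points. We undo the scaling and take the union over $j\in I_a$ and $k\in I_b$. This gives a set $\Gamma(R)\subset\R^2$ of at most $CL^6$ points with the following property. If $|T_{j,k}^\zeta(z_R)|>1/(2L)$ for some $j\in I_a$ and $k\in I_b$, then there is $\gamma=(\gamma_1,\gamma_2)\in\Gamma(R)$ with
\begin{equation}\label{near}
|\xi-\gamma_1|\le2^{a\ell},\qquad|\eta-\gamma_2|\le2^{b\ell}.
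\end{equation}
By \eqref{lip}, for $z\in R$ the numbers $|T_{j,k}^\zeta(z)|$ and $|T_{j,k}^\zeta(z_R)|$ differ by at most $C2^{-\ell}\le1/(2L)$. Consequently, \eqref{near} holds for some $\gamma\in\Gamma(R)$ whenever $z\in R$ and $(a,b)$ is active for $(z,\zeta)$.

Let $a'\ge a+2$ and $b'\ge b+2$. The kernel $K_{I_{a'}}(t)K_{J_{b'}}(s)$ has $L^1$ norm at most $CL^2$, and it is supported where
\begin{equation}\label{supp}
|t|\le2^{-(a+1)\ell},\qquad|s|\le2^{-(b+1)\ell}.
\end{equation}
Therefore \eqref{near} implies
\begin{equation}\label{freeze}
|T_{I_{a'},J_{b'}}^\zeta(z)-T_{I_{a'},J_{b'}}^\gamma(z)|\le CL^22^{-\ell}\le\ell .
\end{equation}

By \eqref{supp}, the values of $T_{I_{a'},J_{b'}}^\gamma$ on $R$ do not change if $f$ is replaced by $f\mathbf 1_{3R}$. The frequency $\gamma$ is now fixed, so we may apply the $L^p$ bound of Lemma \ref{Lone} in each variable. For $p\ge2$ this gives
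\[
\int_R|T_{I_{a'},J_{b'}}^\gamma|^p\le9\,(C_0p^2)^p|R|,
\]
where $C_0$ is an absolute constant. Choose $p=M/\sqrt{eC_0}$, so that $C_0p^2=\ell/e$. Since $M\ge M_0$, we have $p\ge2$, and
\[
\left|\left\{z\in R:\ |T_{I_{a'},J_{b'}}^\gamma(z)|>\ell\right\}\right|\le9e^{-p}|R| .
\]
Let $E_2$ be the union of these sets over all $(a,b)$, all $R$, all $\gamma\in\Gamma(R)$ and all admissible $(a',b')$. Then
\[
|E_2|\lesssim M^4L^6e^{-p}\lesssim e^{-cM}.
\]
Outside $E_2$ the required bound follows from \eqref{freeze}.
\end{proof}

The last lemma is Fefferman's computation \cite{Fe1} with a smooth cutoff. Fix a smooth function $\chi$, compactly supported in $(0,3)$, with $0\le\chi\le1$ and $\chi=1$ on $[1,2]$. Let $h_\lambda$ be the periodization of $\chi(x)\chi(y)e^{i\lambda xy}$. We denote the Dirichlet kernel by
\[
D_m(t)=\frac{\sin(m+1/2)t}{2\sin(t/2)} .
\]

\begin{lemma}\label{Lchirp}
Let $\lambda\ge2$ be an integer, $(x,y)\in[1,2]^2$, $m=\lfloor\lambda y\rfloor$ and $n=\lfloor\lambda x\rfloor$. Then $\lambda\le m,n\le2\lambda$ and
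\[
|S_{mn}h_\lambda(x,y)|\ge\frac{\log\lambda}{2\pi}-C .
\]
\end{lemma}

\begin{proof}
Put $\mu=m+1/2$, $\nu=n+1/2$ and $\rho(s)=\chi(y+s)\,s/(2\sin(s/2))$. The function $\rho$ is smooth uniformly in $y$, it is supported in $[-2,2]$, and $\rho(0)=1$. Integrating first in the second variable, we find
\[
S_{mn}h_\lambda(x,y)=\frac{e^{i\lambda xy}}\pi\int_{-\pi}^\pi\chi(x+t)e^{i\lambda yt}\,G(\lambda(x+t))\,D_m(t)\,dt,
\]
where
\[
G(\tau)=\frac1\pi\int_\R\rho(s)e^{i\tau s}\frac{\sin\nu s}s\,ds=\frac1{2\pi}\int_{-\nu-\tau}^{\nu-\tau}\widehat\rho(r)\,dr .
\]
We have $\int\widehat\rho=2\pi$, the function $\widehat\rho$ decays rapidly, and $|\nu-\lambda x|\le1/2$. Hence, for $x+t>0$,
\[
G(\lambda(x+t))=\mathbf 1_{\{t<0\}}+O\big((1+\lambda|t|)^{-1}\big).
\]
Since $|D_m(t)|\lesssim\min(\lambda,1/|t|)$, the error term contributes $O(1)$. Finally, $\chi(x+t)\sin\lambda yt=\sin\mu t+O(|t|)$, and so
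\begin{align*}
\operatorname{Im}\int_{-\pi}^0\chi(x+t)e^{i\lambda yt}D_m(t)\,dt
&=\int_{-\pi}^0\frac{\sin^2\mu t}t\,dt+O(1)\\
&=-\frac12\log\lambda+O(1).\qedhere
\end{align*}
\end{proof}

\section{Proof of Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $f$ is a Borel function with $|f|\le1$ everywhere. Let $M$ be the least positive integer with $2^{M^3}\ge N$. Then
\begin{equation}\label{LN}
\log_2N\le L=M^3\le8\log_2N .
\end{equation}
If $M<M_0$, the assertion holds with a large enough $C$. So let $M\ge M_0$, and put $I=(0,L]$.

For $0\le m\le N$ and $|t|\le\pi$ write $D_m(t)=K_I(t)\sin\mu t+r_m(t)$, where $\mu=m+1/2$ and
\[
r_m(t)=\left(\frac1{2\sin(t/2)}-\frac{\phi(t)}t\right)\sin\mu t+\phi(2^Lt)\,\frac{\sin\mu t}t .
\]
We have $\int_{-\pi}^\pi|r_m|\lesssim1+\mu2^{-L}\lesssim1$ and $\|K_I\|_1\lesssim L$. Substitute this decomposition for both kernels in
\[
S_{mn}f(z)=\frac1{\pi^2}\int_{-\pi}^\pi\int_{-\pi}^\pi f(x+t,y+s)D_m(t)D_n(s)\,dt\,ds .
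\]
The terms containing $r_m$ or $r_n$ are $O(L)$. Expressing the sines in the remaining term through exponentials, we obtain
\begin{equation}\label{red}
S_N^*f(z)\le T_{I,I}^*(z)+CL .
\end{equation}

Let $E_1$ and $E_2$ be the sets from Lemmas \ref{Lstair} and \ref{Ldeep}. Fix $z\in Q_0\setminus(E_1\cup E_2)$ and $\zeta\in\R^2$. Let $U$ be the smallest upper set containing all blocks that are active for $(z,\zeta)$. Then
\[
T_{I,I}^\zeta(z)=\Bigg(\sum_{(a,b)\notin U}+\sum_{(a,b)\in\partial U}+\sum_{(a,b)\in U^\circ}\Bigg)T_{I_a,I_b}^\zeta(z)=\Sigma_1+\Sigma_2+\Sigma_3 .
\]

No block outside $U$ is active. So $\Sigma_1$ consists of at most $L^2$ terms $T_{j,k}^\zeta(z)$, each of modulus at most $1/L$. Thus $|\Sigma_1|\le L$.

Lemma \ref{Lstair} holds for all upper sets at once, so it applies to $U$. It gives $|\Sigma_2|\lesssim L$.

To estimate $\Sigma_3$, take a column $a'$ that meets $U^\circ$. Since $U^\circ$ is an upper set, its part in this column has the form $\{a'\}\times\{b',\dots,M\}$. The contribution of this part to $\Sigma_3$ is $T_{I_{a'},J_{b'}}^\zeta(z)$. We have $(a'-2,b'-2)\in U$, so there is an active block $(a,b)$ with $a\le a'-2$ and $b\le b'-2$. By Lemma \ref{Ldeep}, the contribution of the column is at most $2\ell$ in modulus. Hence $|\Sigma_3|\le2M\ell=2L$.

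The exceptional sets do not depend on $\zeta$. Therefore $T_{I,I}^*\lesssim L$ on $Q_0$ outside a set of measure at most $Ce^{-cM}$. The torus is covered by $49$ translates of $Q_0$. Applying the last estimate to the corresponding translates of $f$, and using \eqref{red} and \eqref{LN}, we obtain the theorem.
\end{proof}

Denote by $S_m^{(1)}$ the $m$-th partial sum operator in the first variable. For $k\ge0$, let $V_k$ be the Fourier multiplier on $\T^2$ with symbol $\phi(2^{-k-1}\tau_1)\phi(2^{-k-1}\tau_2)$. The symbol equals $1$ on $[-2^k,2^k]^2$ and vanishes outside $(-2^{k+1},2^{k+1})^2$. So, if $k\ge1$, $m\le n$ and $2^k\le n<2^{k+1}$, then
\begin{equation}\label{V}
S_{mn}V_{k+1}=S_{mn},\qquad S_{mn}V_{k-1}=S_m^{(1)}V_{k-1}.
\end{equation}
The operator $V_k$ is a convolution on $\R^2$ with an $L^1$-normalized dilate of a fixed Schwartz function of integral $1$. Minkowski's inequality and the subadditivity of moduli of continuity give
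\begin{equation}\label{jack}
\|f-V_kf\|_\infty\lesssim\omega(f,2^{-k}),\qquad\|f-V_kf\|_{\bmo}\lesssim\omega_{\bmo}(f,2^{-k}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{conv}]
Put $W_k=V_{k+1}-V_{k-1}$ for $k\ge2$. The kernel of $W_k$ is an $L^1$-normalized dilate of a fixed Schwartz function of integral zero. Hence $\|W_kg\|_\infty\lesssim\|g\|_{\bmo}$. Since $W_kV_{k-2}=0$, it follows from \eqref{jack} that
\[
\|W_kf\|_\infty=\|W_k(f-V_{k-2}f)\|_\infty\lesssim\omega_{\bmo}(f,2^{-k})=o(1/k).
\]
Apply Theorem \ref{main} to $W_kf$ with $N=2^{k+1}$. The series $\sum_k\exp(-ck^{1/3})$ converges. So, by the Borel--Cantelli lemma, for a.e. $z$ and all large $k$,
\begin{equation}\label{BC}
S_{2^{k+1}}^*(W_kf)(z)\lesssim k\|W_kf\|_\infty=o(1).
\end{equation}

By symmetry it is enough to consider $m\le n$. If $2^k\le n<2^{k+1}$, then \eqref{V} gives
\[
S_{mn}f=V_{k-1}S_m^{(1)}f+S_{mn}W_kf .
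\]
The last term tends to zero a.e. by \eqref{BC}. For the first term we have
\[
\sup_{m,k}|V_{k-1}S_m^{(1)}f|\lesssim\mathcal M\Big(\sup_m|S_m^{(1)}f|\Big),
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator. The right side defines a bounded operator on $L^2(\T^2)$, by the Carleson--Hunt theorem. For a trigonometric polynomial $P$ we have $V_{k-1}S_m^{(1)}P=P$ when $m$ and $k$ are large. Since $f\in\bmo(\T^2)\subset L^2(\T^2)$, the usual density argument shows that $V_{k-1}S_m^{(1)}f\to f$ a.e. as $m,k\to\infty$. This proves convergence.

If $o$ is replaced by $O$, the same estimates show that both terms are bounded at a.e. point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
(a) Put $g_k=f-V_{k-1}f$. By \eqref{jack}, Theorem \ref{main} and the Borel--Cantelli lemma, for a.e. $z$ and all large $k$,
\[
S_{2^{k+1}}^*g_k(z)\lesssim k\,\omega(f,2^{-k}).
\]
Let $2\le m\le n$ and $2^k\le n<2^{k+1}$. By \eqref{V},
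\[
S_{mn}f-f=S_{mn}g_k-S_m^{(1)}g_k+(S_m^{(1)}f-f).
\]
For large $n$, the first term at $z$ is at most $C\omega(f,1/n)\log n$ in modulus. So is the second, since the Lebesgue constants are $O(\log m)$. By \eqref{leb}, the third is at most $C\omega(f,1/m)\log m$. The case $n\le m$ is symmetric.

(b) Choose a periodic sequence of points $z_k$ such that the squares $z_k+[1,2]^2$ cover $\T^2$. We select numbers $3\le\lambda_1<\lambda_2<\cdots$ from $\Lambda$ by induction. With the notation
\[
\omega_k=\omega(1/\lambda_k),\qquad f_k=\sum_{r\le k}\omega_rh_{\lambda_r}(\cdot-z_r),
\]
we require that
\begin{gather}
\omega_{k+1}\le\frac{\omega_k}{2\log^2\lambda_k},\qquad\lambda_{k+1}\omega_{k+1}\ge2\lambda_k\omega_k,\label{c1}\\
\|S_{mn}f_k-f_k\|_\infty\le\omega_{k+1}\quad\text{for }m,n\ge\lambda_{k+1}.\label{c2}
\end{gather}
This is possible because $\omega(1/\lambda)\to0$ and $\lambda\,\omega(1/\lambda)\to\infty$ along $\Lambda$, while the left side of \eqref{c2} is $O(1/\min(m,n))$ for the smooth function $f_k$. Let $f$ be the uniform limit of $f_k$.

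We have $\omega(h_\lambda,\delta)\lesssim\min(1,\lambda\delta)$. If $1/\lambda_{k+1}<\delta\le1/\lambda_k$, then \eqref{c1} gives
\[
\omega(f,\delta)\lesssim\lambda_k\omega_k\delta+\omega_{k+1}\lesssim\omega(\delta).
\]
Here we used $\omega_k\le2\omega(\delta)/(\lambda_k\delta)$, which follows from subadditivity. Thus $f\in H^\omega$.

Let $k\ge2$ and $z\in z_k+[1,2]^2$. Choose $m,n\in[\lambda_k,2\lambda_k]$ as in Lemma \ref{Lchirp}, for the point $z-z_k$. By \eqref{c2}, the function $f_{k-1}$ contributes at most $\omega_k$ to $|S_{mn}f(z)-f(z)|$. By \eqref{c1} and the bound for the Lebesgue constants, $f-f_k$ contributes at most $C\omega_{k+1}\log^2\lambda_k\lesssim\omega_k$. Hence
\[
|S_{mn}f(z)-f(z)|\ge\omega_k\left(\frac{\log\lambda_k}{2\pi}-C\right)\ge\frac17\,\omega_k\log\lambda_k
\]
for large $k$. Every point of $\T^2$ lies in infinitely many of the squares $z_k+[1,2]^2$, so (b) is proved.
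\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
If \eqref{cond} holds, then every $f\in H^\omega$ satisfies \eqref{DL}, and Theorem \ref{conv} applies.

If \eqref{cond} fails, then there are $\varepsilon>0$ and an infinite set $\Lambda$ of positive integers on which $\omega(1/\lambda)\log\lambda\ge\varepsilon$. In particular, $\lambda\,\omega(1/\lambda)\to\infty$ along $\Lambda$. For the function $f\in H^\omega$ given by Theorem \ref{rate}(b), there is no point $z$ at which $S_{mn}f(z)\to f(z)$. On the other hand, $S_{nn}f\to f$ in $L^2$, so a subsequence of the square sums converges to $f$ a.e. Therefore, at almost every point, the rectangular sums cannot have any other limit, and the series diverges.
\end{proof}

\end{document}
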